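# Overlapping Bi-unitaries and Rigid Hyperfinite $A_\infty$-Subfactors

Claude

*Autonomous unpublished manuscript*

## Summary

An inclusion $N\subset M$ of $II_1$ factors with finite index at least 4 is an *$A_\infty$-subfactor* if its higher relative commutants are generated by the Jones projections of [Jo]. The hyperfinite ones decide whether the index of an irreducible hyperfinite subfactor must be the squared norm of a graph. Indeed, every number from $2+\sqrt5$ upwards is such a squared norm, and by a theorem of Haagerup every irreducible subfactor with index in $(4,2+\sqrt5]$ is an $A_\infty$-subfactor (see the introduction of [Po2]).

S. Popa proposed in [Po2] a way to reach this restriction. A *$W^*$-representation* of $N\subset M$ is a non-degenerate commuting square embedding into an inclusion $\mathcal N\subset^{\mathcal E}\mathcal M$ of atomic von Neumann algebras. A *hypertrace* is a state $\varphi=\varphi\circ\mathcal E$ on $\mathcal M$ with $M$ in its centralizer. The subfactor is *weakly amenable* if some $W^*$-representation with an $\mathcal E$-invariant semifinite trace has a hypertrace. Popa proved that the index of a weakly amenable extremal subfactor is the squared norm of a graph. He conjectured that every hyperfinite $A_\infty$-subfactor is weakly amenable, and more precisely that a certain universal representation has a hypertrace (ufc-amenability).

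The main source of hyperfinite $A_\infty$-subfactors has been ladders of commuting squares. It gives the examples of Ocneanu and of Haagerup and Schou [Sch], of Bisch [Bi], of Bisch and Cáceres [BC], and of Bisch and Nicoara [BN]. Kitamura [Ki] has further examples of integer index. A ladder provides the kind of approximation that the conjecture predicts. Hyperfinite subfactors with strong rigidity properties have instead come from group actions [BH], [BNP]. Their standard invariants record the group, so they are not $A_\infty$-subfactors.

We show that the conjecture is false in both forms.

**Theorem.** *For every integer $d\ge3$ there is a hyperfinite $A_\infty$-subfactor $N\subset M$ of index $d^2$ with the following properties.*

*(a) No $W^*$-representation of $N\subset M$ has a hypertrace.*

*(b) It is not the limit of a ladder of commuting squares of multi-matrix algebras, finite or infinite dimensional.*

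*(c) $N$ contains no non-trivial central sequence of $M$.*

*(d) Its relative fundamental group is countable, and so is its automorphism group modulo the inner automorphisms coming from $N$.*

The bound on $d$ is sharp, since the hyperfinite $A_\infty$-subfactor of index 4 is amenable. We do not decide the conjecture for indices below $2+\sqrt5$, nor which of those indices occur.

The tool is the bi-unitary condition of Ocneanu, Haagerup and Schou [Sch, Section 1]. The simplest ladder multiplies bi-unitary $d\times d$ matrices whose entries lie in mutually commuting algebras. We observe that neighbouring factors may have non-commuting entries, provided that they act on orthogonal subspaces of $\mathbb C^d$. The product is still bi-unitary, so the index is unchanged, but the steps of the ladder now overlap.

Section 1 contains this construction. In section 2 we choose the subspaces so that the standard invariant is trivial. In section 3 we show that the overlaps force a form of property (T) on the inclusion. Statements (a)–(d) are deduced from it in section 4.

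## 1. The Bi-unitary Condition for Overlapping Unitaries

Put $\omega=e^{2\pi i/3}$. Let $u_1,u_2,\dots$ be unitaries with
$$u_i^3=1,\qquad u_iu_{i+1}=\omega u_{i+1}u_i,\qquad u_iu_j=u_ju_i\quad(|i-j|\ge2).$$
Let $(R,\tau)$ be the tracial von Neumann algebra in which the monomials $u_1^{a_1}u_2^{a_2}\cdots$ form an orthonormal basis, and let $R_n$ be generated by $u_1,\dots,u_n$. A monomial whose last factor is $u_r^{\pm1}$ does not commute with $u_{r+1}$. Hence

**(1.1)** averaging over the conjugations by monomials of $R_{n+1}$ sends each $y\in R_n$ to $\tau(y)1$.

In particular $R$ is the hyperfinite $II_1$ factor.

Fix a transcendental number $\lambda$ of modulus 1, so close to $\omega$ that
$$\Big|\,1-\tfrac13|\lambda^n-1|^2\Big|\le0.01\qquad(n=1,2).\tag{1.2}$$
Put $e_i=\frac13(1+u_i+u_i^2)$ and $g_i=1+(\lambda-1)e_i$.

Let $V=\mathbb C^d$ and $M=M_d\otimes R$. We regard $M_d$ and $R$ as subalgebras of $M$ and write $\tau$ for its trace. For $W=(W_{ij})\in M$ put $\overline W=(W_{ij}^*)$. We call $W$ *bi-unitary* if $W$ and $\overline W$ are unitary. This is the condition of [Sch] when each corner of the square is a factor.

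Let $P_1,P_2,\dots\in M_d$ be real rank one projections with
$$P_iP_{i+1}=0.\tag{1.3}$$
Define unitaries
$$w_i=1+(\lambda-1)P_i\otimes e_i,\qquad W_{a,b}=w_{a+1}w_{a+2}\cdots w_b .$$

**Lemma 1.1.** *$W_{a,b}$ is bi-unitary, and $\overline{W_{a,b}}=w_{a+1}^*w_{a+2}^*\cdots w_b^*$.*

*Proof.* We have
$$W_{a,b}=\sum_{a<s_1<\dots<s_m\le b}(\lambda-1)^m\,P_{s_1}\cdots P_{s_m}\otimes e_{s_1}\cdots e_{s_m}.$$
By (1.3) a non-zero term contains no two consecutive indices. Its second factor is then a product of commuting projections, hence self-adjoint, and its first factor is real. So the bar only replaces $\lambda$ by $\bar\lambda$. $\square$

For $x\in R_n$ the elements
$$\rho(x)=W_{0,b}\,x\,W_{0,b}^*,\qquad \bar\rho(x)=\overline{W_{0,b}}\;x\;\overline{W_{0,b}}^{\,*}$$
do not depend on $b\ge n+1$, and they lie in $M_d\otimes R_{n+1}$. Both maps preserve the trace, so they extend to $R$. Put $N=\rho(R)\subset M$, and let $E$ be the trace preserving expectation onto $N$.

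**Lemma 1.2.** *$E(W_{0,n}\,q\,W_{0,n}^*)=\tau(q)1$ for all $q\in M_d$ and $n\ge0$.*

*Proof.* Let $b>n$, $x\in R_{b-1}$ and $W=W_{n,b}$. Since $\overline W$ is unitary,
$$\tau\big((WxW^*)_{ij}\big)=\tau\Big(x\sum_lW_{jl}^*W_{il}\Big)=\delta_{ij}\tau(x).$$
Therefore $\tau(W_{0,n}qW_{0,n}^*\,\rho(x))=\tau(qWxW^*)=\tau(q)\tau(x)$. $\square$

Fix $k\ge1$. On $V^{\otimes2k}\otimes L^2(R)$ put
$$\mathbf W_{a,b}=W_{a,b}^{(1)}\;\overline{W_{a,b}}^{(2)}\;W_{a,b}^{(3)}\cdots\overline{W_{a,b}}^{(2k)},$$
where the superscript tells which copy of $V$ is used. Composing $\rho$ and $\bar\rho$ alternately gives a representation $\pi$ of $R$ with
$$\pi(x)=\mathbf W_{0,b}\,x\,\mathbf W_{0,b}^*\qquad(x\in R_{b-2k}).\tag{1.4}$$
A vector $t$ is *central* if $\pi(x)t=tx$ for all $x\in R$.

Let $\cup=\sum_j\varepsilon_j\otimes\varepsilon_j$, where $(\varepsilon_j)$ is any real orthonormal basis of $V$. Let $TL_k\subset V^{\otimes2k}$ be spanned by the tensors obtained by placing copies of $\cup$ along a non-crossing pairing. We identify $V^{\otimes 2k}$ with $V^{\otimes 2k}\otimes1$.

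**Proposition 1.3.** *Every $\mathbf W_{a,b}$ fixes $TL_k$ pointwise, and $[M:N]=d^2$. If for every $k$ all central vectors lie in $TL_k$, then $N\subset M$ is an $A_\infty$-subfactor.*

*Proof.* For bi-unitary $W$, the relations $\sum_jW_{ij}W_{lj}^*=\sum_jW_{ij}^*W_{lj}=\delta_{il}$ say that $W^{(1)}\overline W^{(2)}$ and $\overline W^{(1)}W^{(2)}$ fix $\cup\otimes L^2(R)$ pointwise. Removing one innermost pair at a time gives the first claim.

Let $\mathcal X$ and $\mathcal Y$ be $V\otimes L^2(R)$ with the usual right action and with left actions $\rho$ and $\bar\rho$. By the above, $\eta\mapsto\cup\otimes\eta$ is a bimodule map from $L^2(R)$ into each of $\mathcal X\otimes_R\mathcal Y$ and $\mathcal Y\otimes_R\mathcal X$. These maps solve the conjugate equations, so $\mathcal Y$ is the conjugate of $\mathcal X$.

The algebra $M$ is the commutant of the right action on $\mathcal X$. By the usual bimodule description of a subfactor [JS], the index is the product $d\cdot d$ of the right dimensions of $\mathcal X$ and $\mathcal Y$. Moreover, in the Jones tower with $M_0=M$, the dimension of $N'\cap M_{k-1}$ is that of the space of central vectors of $(\mathcal Y\otimes_R\mathcal X)^{\otimes k}$. This is the bimodule given by $\pi$.

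Under the hypothesis, that dimension is at most the $k$-th Catalan number. The Jones projections already generate a subalgebra of this dimension. $\square$

The entries of consecutive $w_i$ do not commute, so $\mathbf W_{0,b}$ need not equal $\mathbf W_{0,n}\mathbf W_{n,b}$. The next lemma replaces that identity.

**Lemma 1.4.** *If $a+2k\le n\le b$, then $\mathbf W_{0,n}^*\mathbf W_{0,b}=\mathbf W_{a,n}^*\mathbf W_{a,b}$.*

*Proof.* Let $a'\in\{0,a\}$ and $m\in\{n,b\}$. Using Lemma 1.1, cut the $j$-th factor of $\mathbf W_{a',m}$ after position $a+2k-j$. For $j<j'$, the second part of the $j$-th factor commutes with the first part of the $j'$-th factor, since their positions differ by at least 2. Thus $\mathbf W_{a',m}=A_{a'}B_m$ with unitaries $A_{a'}$ independent of $m$ and $B_m$ independent of $a'$. Both sides of the asserted identity equal $B_n^*B_b$. $\square$

## 2. The Higher Relative Commutants

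From now on $d\ge3$. A word in the letters $1,\dots,d$ is *reduced* if no two adjacent letters are equal. Deleting such pairs repeatedly gives the *reduction* of a word.

Let $(\varepsilon_j)$ be the standard basis of $V$. Let $(\varepsilon_j')$ be a real orthonormal basis with algebraic coordinates such that
$$\varepsilon_1'=\tfrac1{\sqrt2}(\varepsilon_2-\varepsilon_3),\qquad \varepsilon_d'=\tfrac1{\sqrt d}(\varepsilon_1+\dots+\varepsilon_d).$$

For each $\nu\ge1$ choose a reduced word in the letters $1,\dots,d-1$ that has length at least 4, begins and ends with 1, and contains every reduced word of length at most $\nu$ in these letters. Write the chosen words one after another, and let $I_\nu\subset\mathbb N$ be the interval of positions occupied by the $\nu$-th.

If position $i\in I_\nu$ carries the letter $j$, let $P_i$ be the projection onto $\varepsilon_j$ for odd $\nu$, and onto $\varepsilon_j'$ for even $\nu$. Since $\varepsilon_1\perp\varepsilon_1'$, condition (1.3) holds. This completes the definition of $N\subset M$.

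Let $\mathcal T_k\subset V^{\otimes2k}$ be spanned by the tensors $\varepsilon_{i_1}\otimes\dots\otimes\varepsilon_{i_{2k}}$ for which $i_1\dots i_{2k}$ has empty reduction. Define $\mathcal T_k'$ in the same way from the second basis.

The following lemma is a form of Chirvasitu's theorem [Ch] that $U_d$ and the dual of the free group topologically generate $U_d^+$. We give a direct proof. It compares row sums in two directions, much as [Sch, Section 2] does to exclude graphs.

**Lemma 2.1.** $\mathcal T_k\cap\mathcal T_k'=TL_k$.

*Proof.* Call the intersection $\mathcal P_k$. It contains $TL_k$, and contracting two cyclically adjacent legs maps it into $\mathcal P_{k-1}$.

Regard $\varepsilon_{i_1}\otimes\dots\otimes\varepsilon_{i_{2k}}$ as the matrix unit on $V^{\otimes k}$ with row $i_1\dots i_k$ and column $i_{2k}\dots i_{k+1}$. This identification is the same for every real orthonormal basis. Then $TL_k$ is the Temperley–Lieb algebra, and $\mathcal T_k$ consists of the matrices whose entries vanish unless row and column have the same reduction. So $\mathcal P_k$ is a $*$-algebra.

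Let the Lie algebra $M_d$ act on $V^{\otimes k}$ by $Z$ on the odd legs and by $-Z^t$ on the even legs. The algebra $\mathcal P_k$ commutes with the action of every $Z$ that is diagonal in one of the two bases. Among these are the diagonal matrices and the matrix of ones, which generate $M_d$ as a Lie algebra. So $\mathcal P_k$ commutes with the whole action. This proves the lemma for $k\le2$.

Let $k\ge3$, and suppose that $\mathcal P_{k-1}=TL_{k-1}$ but $\mathcal P_k\ne TL_k$. Let $f_k\in TL_k$ project onto the common kernel of the Jones projections. Multiplication by a Jones projection is a contraction followed by an insertion of $\cup$, so it maps $\mathcal P_k$ into $TL_k$. Hence $\mathcal P_k=TL_k+f_k\mathcal P_kf_k$. There is therefore a non-zero projection $p\le f_k$ in $\mathcal P_k$ with
$$\operatorname{Tr}p\le\tfrac12\operatorname{Tr}f_k\le\tfrac d2\operatorname{Tr}f_{k-1}.$$
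The partial traces of $p$ over the first leg and over the last leg lie in $TL_{k-1}$ and are killed by its Jones projections. So both equal $\theta f_{k-1}$, where
$$0<\theta=\operatorname{Tr}p/\operatorname{Tr}f_{k-1}\le d/2<d-1.$$

Write $p(\gamma)$ for the diagonal entry of $p$ at a word $\gamma$. A reduced word of length $k$ is the only word of that length with its reduction. So it gives an eigenvector of $p$, with eigenvalue 0 or 1.

Let $\eta$ be reduced of length $k-1$. Any two of its $d-1$ reduced extensions $\eta j$ are joined by a non-zero matrix entry of the Lie algebra action, so they have the same eigenvalue. If that eigenvalue were 1, the partial trace over the last leg would give $\theta\ge d-1$. Thus $p$ vanishes on all reduced words.

Now let $\eta$ be reduced of length $k-2$, with first letter $i$. For each of the $d-1$ reduced words $\eta j$, the diagonal entry of $f_{k-1}$ is 1. The partial trace over the first leg therefore gives $p(i\eta j)=\theta$. The partial trace over the last leg, evaluated at $i\eta$, then gives $\theta\ge(d-1)\theta$. This is a contradiction. $\square$

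**Lemma 2.2.** *If $c\in\mathcal T_k$, $c'\in\mathcal T_k'$ and $\mathbf W_{a,b}\,c'=c$, then $c=c'\in TL_k$.*

*Proof.* This is a finite linear system for $(c,c')$. Its coefficients are Laurent polynomials in $\lambda$ over the algebraic numbers. Since $\lambda$ is transcendental, the solution space has dimension at most that of the system with $\lambda$ replaced by 1. That system reads $c=c'$, so the dimension is at most $\dim TL_k$ by Lemma 2.1. The pairs $(c,c)$ with $c\in TL_k$ are solutions, so there are no others. $\square$

Let $I_\nu=(a,b]$, and use coordinates in the basis belonging to $I_\nu$. Then $W_{a,b}$ is diagonal. Its $j$-th entry $h_j$ is the product of the commuting unitaries $g_i$ over the positions $i\in I_\nu$ with letter $j$. In particular $h_d=1$. Likewise $\mathbf W_{a,b}$ is diagonal, with entry
$$h_\gamma=h_{i_1}h_{i_2}^{-1}h_{i_3}\cdots h_{i_{2k}}^{-1}$$
at the word $\gamma=i_1\dots i_{2k}$. If $\gamma$ has empty reduction, then $h_\gamma=1$. The same applies to subintervals, so

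**(2.1)** if $(a',b']\subset I_\nu$, then $\mathbf W_{a',b'}$ fixes $\mathcal T_k$ pointwise for odd $\nu$, and $\mathcal T_k'$ for even $\nu$.

**Lemma 2.3.** *Let $\gamma$ have length $2k$ and non-empty reduction. There is a reduced word $j_1\dots j_L$ in the letters $1,\dots,d-1$, with $1\le L\le2k$, such that $h_\gamma u_ih_\gamma^*\ne u_i$ whenever this word occupies the positions $i+1,\dots,i+L$ of $I_\nu$.*

*Proof.* Reduce $\gamma$, and then omit the factors $h_d^{\pm1}=1$. Two factors that are now adjacent either have different letters, or were separated by one omitted factor and so have the same exponent. Hence
$$h_\gamma=h_{j_L}^{n_L}\cdots h_{j_1}^{n_1},$$
with $L\ge1$, all $n_s\ne0$, and $j_1\dots j_L$ reduced.

It suffices to prove the following. If $x\in R_r\setminus R_{r-1}$, position $r+1$ has letter $j$, and $n\ne0$, then $h_j^nxh_j^{-n}\in R_{r+1}\setminus R_r$.

The factors of $h_j$ other than $g_{r+1}$ lie in $R_{r-1}$ or commute with $R_{r+1}$. So we may replace $h_j$ by $g_{r+1}$. Write $x=y_0+y_1u_r+y_2u_r^2$ with $y_c\in R_{r-1}$ and $(y_1,y_2)\ne0$. For $c=1,2$ we have
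$$g_{r+1}^n\,u_r^c\,g_{r+1}^{-n}=u_r^c\,\phi_c(u_{r+1}),$$
where $\phi_c$ takes the values $1,\lambda^n,\lambda^{-n}$. It is not constant, so $g_{r+1}^nxg_{r+1}^{-n}\notin R_r$. $\square$

Let $t$ be a central vector, and put $t_n=\mathbf W_{0,n}^*t$.

**Lemma 2.4.** *There are vectors $c_\nu$, in $\mathcal T_k$ for odd $\nu$ and in $\mathcal T_k'$ for even $\nu$, such that, with $I_\nu=(a,b]$,*
$$\max_{a+2k\le m\le b}\|t_m-c_\nu\|\to0\qquad(\nu\to\infty).$$

*Proof.* Take $\nu$ large and put $n=a+2k$. By Lemma 1.4 the vector $y=\mathbf W_{a,m}t_m$ is the same for all $m\in[n,b]$. By (2.1) it is enough to approximate $y$.

Let $\epsilon$ be the distance from $t$ to $V^{\otimes2k}\otimes R_n$. It tends to 0 with $\nu$. Taking $m=n$, we see that $y$ is within $\epsilon$ of some $\tilde y\in V^{\otimes2k}\otimes R_n$. By (1.4), $t_b$ commutes with $R_{b-2k}$. Taking $m=b$, we get for each coordinate $y_\gamma$
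$$h_\gamma xh_\gamma^*\;y_\gamma=y_\gamma\,x\qquad(x\in R_{b-2k}).\tag{2.2}$$

If $\gamma$ has empty reduction, then $y_\gamma$ commutes with $R_{n+1}$. So (1.1) gives $\|y_\gamma-\tau(\tilde y_\gamma)1\|\le\epsilon$.

Otherwise, extend the word of Lemma 2.3 on both sides to a longer reduced word. For large $\nu$ the longer word occurs in $I_\nu$. So there is an $i$ with $n+2k<i\le b-2k$ and
$$z=h_\gamma u_ih_\gamma^*-u_i\ne0.$$
The element $z$ involves only the $u_l$ with $|l-i|\le2k$. Its 2-norm depends only on $\gamma$ and the letters at these positions, so it is bounded below independently of $\nu$. Since $\tilde y_\gamma$ commutes with $u_i$, (2.2) gives
$$\|z\|_2\,\|\tilde y_\gamma\|_2=\|z\tilde y_\gamma\|_2\le2\epsilon.$$
Hence $\|y_\gamma\|=O(\epsilon)$. $\square$

**Theorem 2.5.** *$N\subset M$ is an $A_\infty$-subfactor. In particular it is irreducible.*

*Proof.* Let $\nu$ be odd and large, and let $b$ be the last point of $I_\nu$. Lemma 1.4 gives
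$$\mathbf W_{b-2k,b}\,t_b=\mathbf W_{b-2k,b+2k}\,t_{b+2k}.$$
By Lemma 2.4 and (2.1),
$$\|\mathbf W_{b-2k,b+2k}\,c_{\nu+1}-c_\nu\|\to0.$$
Up to a shift of the indices of the $u_i$, only finitely many operators $\mathbf W_{b-2k,b+2k}$ occur. So Lemma 2.2 and finite dimensionality show that the distance from $c_\nu$ to $TL_k$ tends to 0.

The same then holds for $t_b$. Since $\mathbf W_{0,b}$ fixes $TL_k$, the distance from $t_b$ to $TL_k$ equals that of $t$. Hence $t\in TL_k$, and Proposition 1.3 applies. $\square$

## 3. Rigidity of the Inclusion

Let $\mathcal H$ be a Hilbert $M$-bimodule. We call $\xi\in\mathcal H$ *compatible* if
$$\langle m\,\xi\,n,\xi\rangle=\langle E(m)\,\xi\,n,\xi\rangle\qquad(m\in M,\ n\in N).$$
For a subalgebra $A\subset M$, let $\mathcal H^A$ be the space of vectors commuting with $A$. Put $B=M_d\otimes R_2$.

We shall show that a compatible vector close to $\mathcal H^B$ is close to $\mathcal H^M$. This is a subfactor analogue of the relative property (T) of [Po1]. The argument is modelled on Burger's proof [Bu] of that property for $\mathbb Z^2\subset\mathbb Z^2\rtimes SL_2(\mathbb Z)$. We follow the first position at which a vector fails to commute with the $u_i$, and show that the overlaps move this position towards 1.

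For a unitary $v\in M$ write $[v]\zeta=v\zeta v^*$. Let $x_i$ and $y_i$ be the projections onto the fixed spaces of $[u_i]$ and $[\rho(u_i)]$. The $x_i$ commute with each other, and so do the $y_i$. Also, $x_i$ commutes with $[w_j]$ unless $|i-j|=1$. Put $X_r=x_1\cdots x_r$ and $Y_r=y_1\cdots y_r$, with $X_0=Y_0=1$.

Fix a compatible vector $\xi$, and let $\xi_0$ be its projection onto $\mathcal H^{M_d}$. Define
$$\mu_r=\|(X_{r-1}-X_r)\xi_0\|,\qquad \nu_r=\|(Y_{r-1}-Y_r)\xi\|,\qquad \sigma_r=\max(\mu_r,\nu_r),$$
and for $r\ge2$
$$\kappa_r=\sqrt d\,\|(Y_{r-2}-Y_r)(\xi-\xi_0)\|.$$

Call $r$ *interior* if $r-1,r,r+1$ lie in one of the intervals of section 2. Since the letter $d$ is never used, there is then a rank one projection orthogonal to $P_{r-1},P_r,P_{r+1}$.

In the next three lemmas we fix $r\ge2$ and put $W=W_{0,r+1}$ and $U=[g_r]$. The pair $(q,\ell)$ is one of the following:

- $q=P_r$ and $\ell=1$;
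- if $r$ is interior, $q$ is a rank one projection orthogonal to $P_{r-1},P_r,P_{r+1}$, and $\ell=0$.

In both cases $qP_{r\pm1}=0$, and $q$ commutes with $w_{r-1},w_r,w_{r+1}$. We let $q$ act on $\mathcal H$ from the left.

**Lemma 3.1.** $q\,X_{r-2}[W^*]\xi_0=q\,U^{-\ell}X_{r-2}\,\xi_0$.

*Proof.* Write $\xi_0=X_{r-2}\xi_0+\sum_{s\le r-2}\zeta_s$ with $\zeta_s=(X_{s-1}-X_s)\xi_0$. The operator $[W^*]$ applies $[w_1^*],[w_2^*],\dots$ in this order.

The vector $X_{r-2}\xi_0$ commutes with $M_d\otimes R_{r-2}$, so the first $r-2$ of these operators fix it. After multiplication by $q$ it is supported by $q$ on both sides. So the last three act as $1$, $U^{-\ell}$ and $1$. As $U$ commutes with $X_{r-2}$, this term gives the right-hand side.

It remains to show that $qX_{r-2}[W^*]\zeta_s=0$. The first $s-1$ operators fix $\zeta_s$. Now split $\zeta_s=\zeta'+\zeta''$, where $\zeta'=P_{s+1}\zeta_s=\zeta_sP_{s+1}$. Both parts are killed by $x_s$.

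The vector $[w_s^*]\zeta''$ is killed by $P_{s+1}$ on both sides, so $[w_{s+1}^*]$ fixes it. All the other $[w_j^*]$ with $j\ge s$ commute with $x_s$. So the image of $\zeta''$ is killed by $x_s$.

On $\zeta'$ the operators $[w_s^*],[w_{s+1}^*],[w_{s+2}^*]$ act as $1,[g_{s+1}^*],1$. If $s<r-2$, the remaining operators commute with $x_sx_{s+1}$, and
$$x_sx_{s+1}[g_{s+1}^*]\zeta'=x_sx_{s+1}\zeta'=0.$$
If $s=r-2$, the one remaining operator commutes with $q$, and $qP_{r-1}=0$. $\square$

Put
$$\alpha=(1-x_r)X_{r-2}\,\xi_0,\qquad\beta=(1-x_r)X_{r-2}[W^*]\xi.$$
Let $\mathcal G$ be the algebra of operators generated by left and right multiplication by $R_r$. Conjugation by $[W]$ turns multiplication by $a\in R_r$ into multiplication by $\rho(a)$, on either side. In particular it turns $x_i$ into $y_i$ for $i\le r$.

**Lemma 3.2.** *If $G\in\mathcal G$ and $\|G\|\le1$, then $\big|\,\|G\beta\|-\|GU^{-\ell}\alpha\|\,\big|\le\kappa_r$.*

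*Proof.* The vector $[W]G\beta$ lies in the span of $N\xi N$, and $E(WqW^*)=1/d$ by Lemma 1.2. Compatibility therefore gives
$$\|qG\beta\|^2=\big\langle WqW^*\,[W]G\beta,\ [W]G\beta\big\rangle=\tfrac1d\|G\beta\|^2.$$
The vector $GU^{-\ell}\alpha$ commutes with $M_d$, so
$$\|qGU^{-\ell}\alpha\|^2=\tfrac1d\|GU^{-\ell}\alpha\|^2.$$
Finally, by Lemma 3.1,
$$qG\beta-qGU^{-\ell}\alpha=qG(1-x_r)X_{r-2}[W^*](\xi-\xi_0).$$
The norm of this vector is at most $\|(1-y_r)Y_{r-2}(\xi-\xi_0)\|\le\kappa_r/\sqrt d$. $\square$

**Lemma 3.3.** *For every $r\ge2$ we have $\sigma_r\le1.02\,(\sigma_{r-1}+\kappa_r)$. If $r$ is interior, then $\sigma_r\le0.8\,\sigma_{r-1}+32\,\kappa_r$.*

*Proof.* Put $x=x_{r-1}(1-x_r)$. Then
$$\|x\alpha\|=\mu_r,\quad\|(1-x)\alpha\|\le\mu_{r-1},\quad\|x\beta\|=\nu_r,\quad\|(1-x)\beta\|\le\nu_{r-1}.$$

Write $g_r^n=a_0+a_1u_r+a_2u_r^2$, so that $a_1=a_2=(\lambda^n-1)/3$ and $\sum|a_j|^2=1$. The map $\zeta\mapsto u_r^j\zeta u_r^{-j'}$ multiplies the eigenvalues of $[u_{r-1}]$ by $\omega^{j-j'}$. Also, $[u_r]+[u_r]^2=-1$ on the range of $1-x_r$. Hence
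$$xU^nx=\sum_j|a_j|^2[u_r]^jx=\big(1-\tfrac13|\lambda^n-1|^2\big)x.$$
By (1.2), $\|xU^nx\|\le0.01$ for $n=\pm1,\pm2$.

Apply Lemma 3.2 with $\ell=1$, to $G=x$ and to $G=xU$. This gives
$$\nu_r\le\|xU^{-1}\alpha\|+\kappa_r\le0.01\,\mu_r+\mu_{r-1}+\kappa_r,$$
$$\mu_r\le\|xU\beta\|+\kappa_r\le0.01\,\nu_r+\nu_{r-1}+\kappa_r.$$
The first assertion follows.

Let $r$ be interior. Then both values of $\ell$ are available. So $\nu_r\le\mu_r+\kappa_r$, and $\|G\alpha\|$ differs from $\|GU^{-1}\alpha\|$ by at most $2\kappa_r$. Taking $G=x$ and $G=xU$, we get
$$\|xU^j\alpha\|\ge\mu_r-2\kappa_r\qquad(j=-1,0,1).$$
The three projections $U^{-j}xU^j$ have pairwise products of norm at most $0.01$, so their sum has norm at most $1.02$. Therefore
$$\sqrt3\,(\mu_r-2\kappa_r)\le1.01\sqrt{\mu_r^2+\mu_{r-1}^2}.$$
If $\mu_r\ge0.8\,\mu_{r-1}$, the right-hand side is at most $1.62\,\mu_r$, and so $\mu_r\le31\,\kappa_r$. Thus $\mu_r\le0.8\,\mu_{r-1}+31\,\kappa_r$ in every case, and the second assertion follows. $\square$

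**Theorem 3.4.** *There is a constant $K$ such that, for every compatible vector $\xi$ in every $M$-bimodule $\mathcal H$,*
$$\operatorname{dist}(\xi,\mathcal H^M)\le K\operatorname{dist}(\xi,\mathcal H^B).$$

*Proof.* Let $\Delta=\operatorname{dist}(\xi,\mathcal H^B)$ and put $\kappa_1=\sigma_1$. The algebra $B$ contains $M_d$, $u_1$ and $\rho(u_1)$. So $\|\xi-\xi_0\|\le\Delta$ and $\kappa_1\le\Delta$. Since $\sum_r(Y_{r-2}-Y_r)\le2$, we get
$$\sum_r\kappa_r^2\le(2d+1)\Delta^2.$$

The intervals of section 2 have length at least 4. So among any $L$ consecutive indices at least $L/2-1$ are interior. Iterating Lemma 3.3 gives
$$\sigma_r\le42\sum_{s=1}^r0.91^{\,r-s}\kappa_s,$$
and Young's inequality gives $(\sum_r\sigma_r^2)^{1/2}\le470\sqrt{2d+1}\,\Delta$.

The vector $\lim_rX_r\xi_0$ commutes with $M_d$ and with every $u_i$, so it lies in $\mathcal H^M$. Its distance from $\xi_0$ is $(\sum_r\mu_r^2)^{1/2}$. We may take $K=1+470\sqrt{2d+1}$. $\square$

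## 4. No $W^*$-Representation Has a Hypertrace

The factors $N$ and $M$ are hyperfinite, and $N\subset M$ is an $A_\infty$-subfactor of index $d^2$ by Proposition 1.3 and Theorem 2.5. We now prove statements (a)–(d).

**Theorem 4.1.** *No $W^*$-representation of $N\subset M$ has a hypertrace. In particular $N\subset M$ is neither weakly amenable nor ufc-amenable.*

*Proof.* Suppose that $\varphi$ is a hypertrace on $\mathcal N\subset^{\mathcal E}\mathcal M$. The expectation $\mathcal E$ has finite index, so it is normal and faithful, and it restricts to $E$ on $M$.

Approximate $\varphi$ in the weak$^*$ topology by normal states, compose these with $\mathcal E$, and take convex combinations. This gives normal states $\psi_n=\psi_n\circ\mathcal E$ with $\|v\psi_nv^*-\psi_n\|\to0$ for all $v$ in a finite group of unitaries spanning $B$.

Let $\mathcal H=L^2(\mathcal M)$ be the standard form, and put $\xi_n=\psi_n^{1/2}$. The expectation $\mathcal E$ embeds $L^2(\mathcal N)$ in $\mathcal H$ as an $\mathcal N$-subbimodule containing $\xi_n$. The compression of $m\in M$ to this subspace is $E(m)$. So $\xi_n$ is compatible.

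By the Powers–Størmer inequality, $\operatorname{dist}(\xi_n,\mathcal H^B)\to0$. Theorem 3.4 then gives $\mathcal H^M\ne0$. Since $\mathcal M$ is atomic, $\mathcal H$ is a direct sum of spaces of Hilbert–Schmidt operators. So in some representation $M$ commutes with a non-zero compact operator, and hence has a finite dimensional subrepresentation. This is impossible for a $II_1$ factor. $\square$

**Proposition 4.2.** *There is no increasing sequence of atomic subalgebras $B_n\subset M$, with dense union, whose trace preserving expectations commute with $E$.*

*Proof.* Let $\Phi_n$ be these expectations. The bimodule of $\Phi_n$ has a vector $\xi_n$ with $\langle m\xi_nm',\xi_n\rangle=\tau(\Phi_n(m)m')$. It is compatible because $\Phi_nE=E\Phi_n$. For a unitary $v\in M$,
$$\|v\xi_n-\xi_nv\|^2=2-2\|\Phi_n(v)\|_2^2.$$
This tends to 0 uniformly on the unitaries of $B$. By Theorem 3.4 it tends to 0 uniformly on all unitaries of $M$. But $B_n$ is atomic, so for fixed $n$ we have $\|\Phi_n(v)\|_2\to0$ when the unitaries $v$ tend weakly to 0. This is a contradiction. $\square$

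**Proposition 4.3.** *For all $a\in N$ we have $\|a-\tau(a)1\|_2\le K\|a-E_{B'\cap M}(a)\|_2$. Hence $N$ contains no non-trivial central sequence of $M$.*

*Proof.* The vector $a\in L^2(M)$ is compatible, so Theorem 3.4 applies. $\square$

The last proof is Connes' separability argument [Co].

**Proposition 4.4.** *The group $\operatorname{Aut}(N\subset M)/\{\operatorname{Ad}v:v\in\mathcal U(N)\}$ and the relative fundamental group of $N\subset M$ are countable.*

*Proof.* For $i=1,2$ let $\theta_i:M\to p_iMp_i$ be an isomorphism carrying $N$ onto $p_iNp_i$, where $p_i\in N$ is a projection of trace at least $1/2$. Suppose that $\theta_1$ and $\theta_2$ are sufficiently close in 2-norm on the unit ball of $B$.

Make $p_1L^2(M)p_2$ an $M$-bimodule through $\theta_1$ and $\theta_2$. The vector $\xi=p_1p_2\in N$ is compatible and almost commutes with $B$. By Theorem 3.4 there is a central vector $v$ with $\|v-\xi\|<\|\xi\|$. In particular $E(v)\ne0$.

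Since $M$ is a factor, $v$ is a multiple of a partial isometry from $p_2$ onto $p_1$. Both $v$ and $E(v)$ intertwine $\theta_2$ with $\theta_1$ on $N$, so irreducibility gives $v\in N$. After rescaling $v$, we have $\tau(p_1)=\tau(p_2)$ and $\theta_1=\operatorname{Ad}v\circ\theta_2$.

The restrictions of such isomorphisms to $B$ form a separable metric space. So there are only countably many of them up to partial isometries of $N$. This proves the first assertion. It also shows that the fundamental group meets $[1/2,1]$ in a countable set, so that group is countable. $\square$
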